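\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\rc}{\mathrm{rc}}

\begin{document}
\title[Fell type absorption and amenability of unitary groups]
{Fell type absorption and amenability of unitary groups of $\Z$-stable C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

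\begin{abstract}
Let $A$ be a C$^*$-algebra which is $\Z$-stable or stable. We prove that the unitary group of $A$ is amenable in the norm topology if and only if $A$ is nuclear and every non-zero unital quotient of $A$ has a tracial state. This confirms a conjecture of Alekseev, Schmidt and Thom for such algebras, with no assumption on simplicity, $K$-theory or the UCT. In this case the special unitary group is even extremely amenable. As a consequence, the automorphism groups of the Jiang-Su algebra and of the Razak-Jacelon algebra are extremely amenable.
\end{abstract}
\maketitle

\section{Introduction}

A topological group is \textit{amenable} if each of its continuous actions on a non-empty compact Hausdorff space has an invariant Radon probability measure, and \textit{extremely amenable} if each such action has a fixed point. For unitary groups with weak topologies, amenability characterizes injective von Neumann algebras \cite{dlH} and nuclear C$^*$-algebras \cite{Pat}; see \cite{GP} for extreme amenability. The norm topology is more restrictive. An invariant measure on the state space has a tracial barycenter, so the unitary group of the Cuntz algebra $\mathcal{O}_2$ is not amenable in norm.

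A C$^*$-algebra has the \textit{QTS property} if each of its non-zero unital quotients has a tracial state. Alekseev, Schmidt and Thom conjectured in \cite{AST} that the unitary group of a unital C$^*$-algebra $A$ is amenable in norm if and only if $A$ is nuclear and has the QTS property. They proved this for simple separable stably finite unital $\Z$-stable C$^*$-algebras which satisfy the UCT and have torsion-free $K_0$-group, where $\Z$ is the Jiang-Su algebra \cite{JS}. Their proof combines the classification theorem with the amenability of path and loop groups, which goes back to \cite{MM}. Related results on semigroups of isometries and on the weak topology were obtained by Ozawa in \cite{Oz2}.

We prove the conjecture for all $\Z$-stable C$^*$-algebras and for the unitizations of all stable ones, and we obtain a fixed point theorem at the same time. Let $\SU(A)$ be the closed subgroup of the unitary group $\U(A)$ generated by the elements $e^{\ii h}$, where $h\in A$ is self-adjoint and vanishes under every tracial state.

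\begin{thmA} (Theorem \ref{thm:main}) \ \\
Let $A$ be a C$^*$-algebra which is $\Z$-stable or stable. The following are equivalent: \\
(i) $\U(A)$ is amenable in the norm topology, \\
(ii) $\SU(A)$ is extremely amenable in the norm topology, \\
(iii) the minimal unitization $A^{\sim}$ is strongly amenable, \\
(iv) $A$ is nuclear and has the QTS property.
\end{thmA}

In particular, a C$^*$-algebra $A$ is nuclear if and only if the identity component of $\U(A\otimes\K)$ is extremely amenable in norm. The extreme amenability of $\U(\K)$ is due to Gromov and Milman \cite{GM}.

Our second result concerns automorphism groups, with the topology of pointwise norm convergence. In \cite{EFH}, Eagle, Farah, Hart, Kadets, Kalashnyk and Lupini realized UHF algebras and $\Z$ as Fra\"iss\'e limits, and showed that the automorphism group of a UHF algebra is extremely amenable. The Razak-Jacelon algebra $\W$ \cite{J}, \cite{Raz} is also a Fra\"iss\'e limit \cite{JV}. For such a limit, extreme amenability of the automorphism group amounts to a Ramsey theorem for the building blocks \cite{MT}. The argument for UHF algebras uses concentration of measure on large compact groups of unitaries. It is not available for $\Z$ and $\W$, where every compact group of unitaries consists of scalars. As far as we know, the problem has remained open for both algebras.

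\begin{thmB} (Corollary \ref{cor:aut}) \ \\
The groups $\Aut(\Z)$ and $\Aut(\W)$ are extremely amenable. So is the automorphism group of every finite strongly self-absorbing C$^*$-algebra.
\end{thmB}

For $\Z$-stable algebras, both theorems come from an approximate form of Fell's absorption principle, in which matrices take the place of the regular representation of a free group.

\begin{thmC} (Theorem \ref{thm:absorption}) \ \\
Let $A$ be a unital nuclear C$^*$-algebra with the QTS property, and let $\ell\geq 2$ be an integer. For any $u_1,\dots,u_k\in\SU(A)$ and $\varepsilon>0$, there exist unitaries $m_1,\dots,m_k\in M_{\ell^\infty}$ and $W\in A\otimes M_{\ell^\infty}$ such that
$$
\|W(1\otimes m_j)W^*-u_j\otimes m_j\|<\varepsilon \qquad (1\leq j\leq k).
$$
\end{thmC}

The plan of the proof of Theorem C is taken from Nawata's equivariant absorption theorem for $\W$ \cite{Na}. There a cocycle is trivialized by Connes' $2\times 2$ matrix trick, that is, by proving that two projections in a fixed point algebra are equivalent. This is done in two steps \cite[Lemma 6.2]{Na}. First, comparison in the fixed point algebra matches the projections up to a remainder of small trace. The comparison comes from summing translates with orthogonal ranges over a F{\o}lner set \cite[Theorem 3.5]{Na}, a technique which originates in work of Matui, Sato and Szab\'o (see \cite{MS}, \cite{Sza}). Second, the remainder is removed by a property which, for the model action, is derived from a stable uniqueness theorem.

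In our situation $u_1,\dots,u_k$ define a cocycle for the action of the free group $\mathbb{F}_k$ generated by the automorphisms $\mathrm{id}\otimes\Ad(m_j)$, and Theorem C says that this cocycle is close to a coboundary. For $k\geq 2$ the action is not amenable, so neither \cite{Na} nor Gardella's recent classification theorem \cite{Ga} applies. We carry out the same two steps with the amenability of $A$ in place of that of the group. The F{\o}lner set is replaced by Ozawa's symmetric approximate diagonal \cite{Oz1}, and the translates by the random matrices of Haagerup and Thorbj{\o}rnsen \cite{HT1}, \cite{HT2}. A further difficulty is that the number of summands used for stable uniqueness has to be fixed before the remainder is known. We overcome it by a universal bound for lengths of homotopies.

The sections are arranged as follows. Section \ref{sec:pre} contains notation and quoted results. The comparison step is done in Section \ref{sec:comparison}, and the bound for homotopies is proved in Section \ref{sec:length}. They are combined in Section \ref{sec:absorption} to give Theorem C. In Section \ref{sec:exist} we construct almost equivariant Lipschitz maps from compact groups into $\SU(A)$. Theorems A and B are deduced in Section \ref{sec:main}.

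\section{Preliminaries}\label{sec:pre}

Here we fix our conventions and state the results to be quoted. General background can be found in \cite{Bla}.

For a C$^*$-algebra $A$, let $A^{\sim}$ be $A$ if $A$ is unital and its unitization otherwise. The set $T(A)$ of tracial states may be empty. For $\tau\in T(A)$, we write $\Tr_\tau$ for the unnormalized trace $\tau\otimes\Tr$ on $M_n(A)$ and for its normal extension to $M_n(A^{**})$. If $b\in M_n(A)$ is positive, then $\her(b)$ is the hereditary subalgebra generated by $b$, and $d_\tau(b)$ is the value of $\Tr_\tau$ at the support projection of $b$. The space of $n\times n'$ matrices over $A$ is denoted by $M_{n,n'}(A)$. Throughout, $\ell\geq 2$ is an integer and $D:=M_{\ell^\infty}$.

\subsection{Unitary groups}

Let $\U(A)$ be the group of unitaries $u\in A^{\sim}$ with $u-1\in A$. It always carries the norm topology, and $\U_0(A)$ is its identity component. If $A$ is non-unital, then $\U(A^\sim)=\mathbb{T}\times\U(A)$. Put
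$$
A_0:=\{h\in A\;|\;h=h^*,\ \tau(h)=0\text{ for any }\tau\in T(A)\},
$$
so that $\SU(A)$ is the closed subgroup generated by $\exp(\ii A_0)$. Note that $\SU(A)=\SU(A^\sim)$. A homomorphism $\varphi:A\to B$ maps $A_0$ into $B_0$. Hence the contractive group homomorphism $u\mapsto 1+\varphi(u-1)$ maps $\SU(A)$ into $\SU(B)$. In particular, $\SU(A)$ is invariant under $\Aut(A)$ and normal in $\U(A)$.

Let $A$ be unital. The de la Harpe-Skandalis determinant \cite{HS} of a piecewise smooth path $w$ in $\U(M_n(A))$ is
$$
\Delta_\tau(w):=\frac{1}{2\pi\ii}\int_0^1\Tr_\tau(w_t'w_t^*)\,dt \qquad (\tau\in T(A)).
$$
If $w$ is a loop based at $1$, then Bott periodicity gives $x\in K_0(A)$ such that $\Delta_\tau(w)=\tau_*(x)$ for any $\tau\in T(A)$.

\begin{lem}\label{lem:su}
(i) If $v$ is a smooth path in $\U(A)$ with $v_0=1$ and $\tau(v_t'v_t^*)=0$ for any $t$ and $\tau\in T(A)$, then $v_1\in\SU(A)$. \\
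(ii) If $w\in\U(A)$ and $v\in\U_0(A)$, then $wvw^*v^*\in\SU(A)$. \\
(iii) Let $A$ be unital, and let $v\in\U(M_n(A))$ have distance less than $1/n$ from $\SU(M_n(A))$. Then there is a piecewise smooth path $w$ from $1$ to $v$ with $|\Delta_\tau(w)|\leq 1$ for any $\tau\in T(A)$.
\end{lem}
\begin{proof}
(i) We have $v_t'=\ii h_tv_t$ for a continuous path $h$ in $A_0$. Hence $v_1$ is a limit of products of elements $e^{\ii h_t/N}$.

(ii) Join $1$ to $v$ by a smooth path $v_t$, and apply (i) to $wv_tw^*v_t^*$.

(iii) Write $v=e^{\ii h_1}\cdots e^{\ii h_s}e^{\ii h}$ with $h_1,\dots,h_s\in M_n(A)_0$ and $\|h\|\leq\pi/(2n)$. The path $e^{\ii th_1}\cdots e^{\ii th_s}e^{\ii th}$ has determinant $\Tr_\tau(h)/(2\pi)$.
\end{proof}

A \textit{tuple} in $\U(A)$ is an element $u=(u_1,\dots,u_k)$ of $\U(A)^k$, where $k$ is fixed in each argument. Products, tensor products and direct sums of tuples are taken componentwise, and the norm of an expression in tuples is the maximum over the components. The $n$-fold direct sum of $u$ is $u^{\oplus n}$. For unital $A$, we write $u\sim_\varepsilon v$ if $\|WuW^*-v\|<\varepsilon$ for a single unitary $W\in A$.

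\subsection{The QTS property and approximate diagonals}

It suffices to test the QTS property on simple unital quotients. A C$^*$-algebra $A$ has it if and only if $A^{\sim}$ has it, because a quotient of $A^\sim$ either has a character or is a quotient of $A$. The property passes from $A$ to $M_n(A)$ and $A\otimes D$. Stable algebras have no non-zero unital quotients, so they have the QTS property.

Let $A$ be unital, and let $\|\cdot\|_\wedge$ be the projective tensor norm. An \textit{approximate diagonal} is a $\|\cdot\|_\wedge$-bounded net of finite sums $\sum_ix_i\otimes y_i$ such that $\sum_ix_iy_i\to 1$ and $\|\sum_i(ax_i\otimes y_i-x_i\otimes y_ia)\|_\wedge\to 0$ for any $a\in A$. We call $A$ \textit{strongly amenable} if it has an approximate diagonal in the convex hull of $\{u\otimes u^*\;|\;u\in\U(A)\}$. Ozawa's theorem below builds on Haagerup's theorem \cite{Ha1}.

\begin{thm}\label{thm:ozawa} (\cite[Corollary 2]{Oz1}). \ \\
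Let $A$ be a unital nuclear C$^*$-algebra with the QTS property. Then there is a net of finite families $(a_i)_i$ in $A$ such that both $\sum_ia_i\otimes a_i^*$ and $\sum_ia_i^*\otimes a_i$ are approximate diagonals.
\end{thm}

Along such a net we have $\sum_ia_ia_i^*\to 1$, $\sum_ia_i^*a_i\to 1$ and
\begin{equation}\label{eq:diagonal}
\Big\|\sum_i ua_iv^*\otimes va_i^*u^*-\sum_ia_i\otimes a_i^*\Big\|_\wedge\to 0
\qquad (u,v\in\U(A)).
\end{equation}

We also need strict comparison without simplicity. It follows from almost unperforation of the Cuntz semigroup \cite[Theorem 4.5]{Ror}, its description by functionals \cite[Proposition 6.2]{ERS} and Haagerup's theorem on quasitraces \cite{Ha2}. Note that a functional which is infinite at the unit is infinite at every full element.

\begin{pro}\label{pro:strict}
Let $B$ be a unital nuclear $\Z$-stable C$^*$-algebra, and let $a,b$ be positive matrices over $B$ with $b$ full. If there is $c<1$ such that $d_\tau(a)\leq c\,d_\tau(b)$ for any $\tau\in T(B)$, then $a$ is Cuntz subequivalent to $b$.
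\end{pro}

\subsection{Concentration of measure}

Let $\Omega_{p,q}:=\SU(p)\times\SU(q)$, with its Haar probability measure and the maximum of the two operator norm metrics. The Ricci curvature of $\SU(n)$ for the unnormalized Hilbert-Schmidt metric tends to infinity, and this metric dominates the operator norm. Hence \cite{GM} gives the following. For any $\varepsilon,\theta>0$ there is $n_0$ such that, if $p,q\geq n_0$, then the open $\varepsilon$-neighborhood of every Borel subset of $\Omega_{p,q}$ of measure at least $1/2$ has measure greater than $1-\theta$.

The next proposition is the fixed point argument of \cite{GM}, with Lipschitz maps in place of inclusions of subgroups.

\begin{pro}\label{pro:criterion}
Let $A$ be a C$^*$-algebra. Suppose that for any finite subset $F\subset\exp(\ii A_0)$, $\varepsilon>0$ and $n_0\in\mathbb{N}$, there exist $p,q\geq n_0$, a map $V:\Omega_{p,q}\to\SU(A)$ and measure preserving Borel maps $R_u:\Omega_{p,q}\to\Omega_{p,q}$ $(u\in F)$ such that \\
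(a) $V$ is $2$-Lipschitz in each of its two variables, \\
(b) $\|uV(\omega)-V(R_u\omega)\|<\varepsilon$ for any $u\in F$ and $\omega\in\Omega_{p,q}$. \\
Then $\SU(A)$ is extremely amenable.
\end{pro}
\begin{proof}
Let $\SU(A)$ act continuously on a compact Hausdorff space $X$, and fix $\xi\in X$. Take a finite subset $F\subset\exp(\ii A_0)$, functions $f_1,\dots,f_s\in C(X,\mathbb{R})$ and $\delta>0$. Since $X$ is compact, there is $\varepsilon>0$ such that $\|v-w\|<\varepsilon$ implies $|f_l(v\xi)-f_l(w\xi)|<\delta$ for any $l$. Choose $\theta>0$ with $2\theta s(|F|+1)<1$, choose $n_0$ for $\varepsilon/4$ and $\theta$ as above, and take $V$ and $R_u$ as in the assumption.

By (a), the function $\omega\mapsto f_l(V(\omega)\xi)$ is within $\delta$ of a median out of a set of measure at most $2\theta$. Hence there is $\omega$ such that $\omega$ and all $R_u\omega$ avoid these $s$ exceptional sets. By (b), the point $\zeta:=V(\omega)\xi$ satisfies $|f_l(u\zeta)-f_l(\zeta)|<3\delta$ for any $l$ and $u\in F$. A cluster point of such points is fixed by $\exp(\ii A_0)$, and therefore by $\SU(A)$.
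\end{proof}

\section{Comparison of unitary tuples}\label{sec:comparison}

The aim of this section is to show that, after tensoring with suitable matrices, any tuple approximately contains almost all of any other tuple.

We regard $d\in A^r$ as a row, and write $dg$ for its product with $g\in M_r(\mathbb{C})$. Put
$$
\|d\|_{\rc}:=\max\Big\{\Big\|\sum_id_id_i^*\Big\|^{1/2},\ \Big\|\sum_id_i^*d_i\Big\|^{1/2}\Big\}.
$$
If $g$ is unitary, then neither $\sum_id_id_i^*$ nor $\sum_id_i^*d_i$ changes when $d$ is replaced by $dg$.

The idea of turning an approximate diagonal into a row which intertwines given unitaries with scalar matrices appears in \cite{Oz2}. We need to control the row norm and the column norm together.

\begin{lem}\label{lem:row}
Let $A$ be a unital nuclear C$^*$-algebra with the QTS property, let $u$ and $v$ be tuples in $\U(A)$, and let $\eta>0$. Then there exist $r\in\mathbb{N}$, $a\in A^r$ and a tuple $g$ in $\U(r)$ such that
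$$
\Big\|\sum_ia_ia_i^*-1\Big\|<\eta,\quad \Big\|\sum_ia_i^*a_i-1\Big\|<\eta
\quad\text{and}\quad \|u_jav_j^*-ag_j\|_{\rc}<\eta
$$
for any $j$.
\end{lem}
\begin{proof}
By Theorem \ref{thm:ozawa}, there is $a\in A^s$ which satisfies the first two inequalities and makes the norm in \eqref{eq:diagonal} less than $\eta^2/2$ for each pair $(u_j,v_j)$. We show that $(a,0)\in A^{2s}$ is as required. Fix $j$ and put $b:=u_jav_j^*$.

Every contraction $c\in M_s(\mathbb{C})$ is the upper left corner of some $g\in\U(2s)$. For $d:=(b,0)-(a,0)g$, the positive elements $\sum_id_id_i^*$ and $\sum_id_i^*d_i$ are equal to
\begin{align*}
R(c)&:=\sum_i\big(b_ib_i^*+a_ia_i^*-b_i(ac)_i^*-(ac)_ib_i^*\big),\\
C(c)&:=\sum_i\big(b_i^*b_i+a_i^*a_i-b_i^*(ac)_i-(ac)_i^*b_i\big),
\end{align*}
respectively. These are real affine functions of $c$.

Let $\varphi$ and $\psi$ be states on $A$, and let $H$ be the Hilbert space obtained from $A$ with the inner product $\langle x,y\rangle=\varphi(xy^*)+\psi(y^*x)$. Define $S,T:\mathbb{C}^s\to H$ by $Se_i=b_i$ and $Te_i=a_i$. Then
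$$
\varphi(R(c))+\psi(C(c))=\|S\|_2^2+\|T\|_2^2-2\,\mathrm{Re}\,\Tr(S^*Tc).
$$
The maximum of $\mathrm{Re}\,\Tr(S^*Tc)$ over all contractions $c$ is
$$
\|S^*T\|_1=\big\||S^*|\,|T^*|\big\|_1\geq\Tr(|S^*|\,|T^*|).
$$
Using the Powers-St{\o}rmer inequality and $\langle x,x\rangle\leq 2\|x\|^2$, we get
\begin{align*}
\min_c\big(\varphi(R(c))+\psi(C(c))\big)
&\leq\big\||S^*|-|T^*|\big\|_2^2\leq\|SS^*-TT^*\|_1\\
&\leq 2\Big\|\sum_ib_i\otimes b_i^*-\sum_ia_i\otimes a_i^*\Big\|_\wedge .
\end{align*}
The last number is less than $\eta^2$ and does not depend on $(\varphi,\psi)$. By the minimax theorem, a single contraction $c$ satisfies $\|R(c)\|+\|C(c)\|<\eta^2$. Let $g_j$ be a unitary with corner $c$.
\end{proof}

Rectangular Gaussian matrices with operator coefficients were used to produce isometries in \cite{HT1}. We derive the form that we need from \cite{HT2}. For $d\in A^r$, let $\lambda(d)$ be the minimum of the spectrum of $(\sum_id_i^*d_i)^{1/2}$.

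\begin{lem}\label{lem:gauss}
Let $A$ be a unital nuclear C$^*$-algebra, $\Sigma$ a compact subset of $A^r$, $1\leq n'<n$ and $\eta>0$. Then there exist a power $\nu$ of $\ell$ and $c_1,\dots,c_r\in M_{n,n'}(M_\nu(\mathbb{C}))$ such that $X(d):=\sum_id_i\otimes c_i$ satisfies
$$
\lambda(d)-\sqrt{n'/n}\,\|d\|_{\rc}-\eta\leq|X(d)|\leq 2\|d\|_{\rc}+\eta
$$
for any $d\in\Sigma$, where $|X|=(X^*X)^{1/2}$.
\end{lem}
\begin{proof}
Let $S_{i\alpha\beta}$ and $S'_{i\alpha\beta}$ $(i\leq r,\ \alpha\leq n,\ \beta\leq n')$ be the creation operators of an orthonormal basis on the full Fock space of $\mathbb{C}^{2rnn'}$. They are isometries with mutually orthogonal ranges. The elements $S_{i\alpha\beta}+(S'_{i\alpha\beta})^*$ form a free circular family. Let $C$ be the unital C$^*$-algebra generated by this family. For $d\in A^r$, put
$$
Y(d):=\frac{1}{\sqrt n}\sum_{i,\alpha,\beta}e_{\alpha\beta}\otimes d_i\otimes S_{i\alpha\beta},
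\qquad
Y'(d):=\frac{1}{\sqrt n}\sum_{i,\alpha,\beta}e_{\beta\alpha}\otimes d_i^*\otimes S'_{i\alpha\beta}.
$$
Then
$$
Y(d)^*Y(d)=1_{n'}\otimes\sum_id_i^*d_i\otimes 1,\qquad
Y'(d)^*Y'(d)=\frac{n'}{n}\,1_n\otimes\sum_id_id_i^*\otimes 1.
$$
Hence $Y(d)+Y'(d)^*\in M_{n,n'}(A\otimes C)$ satisfies the stated inequalities with $\eta=0$.

By \cite[Theorem A]{HT2}, the norm of a polynomial in independent normalized GUE matrices converges almost surely to the norm of the same polynomial in a free semicircular family. Thus there is a unital homomorphism from $C$ to $\prod_\nu M_\nu(\mathbb{C})/\bigoplus_\nu M_\nu(\mathbb{C})$, where $\nu$ runs through the powers of $\ell$. Since $A$ is nuclear, it induces a unital homomorphism from $A\otimes C$ to $\prod_\nu M_\nu(A)/\bigoplus_\nu M_\nu(A)$.

Lift the images of the circular elements to bounded sequences of matrices. This gives maps $X_\nu$ of the required form such that, for each $d$, the inequalities hold with an error which tends to $0$ as $\nu\to\infty$. The maps $X_\nu$ are linear and uniformly bounded, so the convergence is uniform on $\Sigma$.
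\end{proof}

The following lemma is a standard matching argument.

\begin{lem}\label{lem:perm}
For any tuple $g$ in $\U(r)$ and $\delta>0$, there exist a power $s$ of $\ell$, elements $y_1,\dots,y_s\in\U(r)$ and permutations $\pi_1,\dots,\pi_k$ of $\{1,\dots,s\}$ such that $\|g_jy_t-y_{\pi_j(t)}\|<\delta$ for any $j$ and $t$.
\end{lem}
\begin{proof}
Let $\mu$ be the Haar probability measure. Partition $\U(r)$ into finitely many Borel cells of positive measure and diameter less than $\delta/4$. Since $\U(r)$ is connected, there is a finite sequence of cells which contains every cell and in which the closures of consecutive cells meet. Splitting the cells which occur more than once, we get an ordered partition into sets of positive measure such that the union of any two consecutive sets has diameter less than $\delta/2$.

Let $s$ be a power of $\ell$ such that each of these sets has measure greater than $1/s$. Going through the sets in order, cut $\U(r)$ into Borel sets $Y_1,\dots,Y_s$ of measure $1/s$. Each $Y_t$ has diameter less than $\delta/2$. The matrix $(s\,\mu(g_jY_t\cap Y_{t'}))_{t,t'}$ is doubly stochastic, so Birkhoff's theorem gives a permutation $\pi_j$ with $g_jY_t\cap Y_{\pi_j(t)}\neq\emptyset$ for any $t$. Take any $y_t\in Y_t$.
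\end{proof}

\begin{thm}\label{thm:comparison}
Let $A$ be a unital nuclear C$^*$-algebra with the QTS property, and let $u$ and $v$ be tuples in $\U(A)$. For any $1\leq n'<n$ and $\varepsilon>0$, there exist a tuple $\sigma$ in $\U(D)$ and an isometry $T\in M_{n,n'}(A\otimes D)$ such that
$$
\|(u\otimes\sigma)^{\oplus n}\,T-T\,(v\otimes\sigma)^{\oplus n'}\|<\varepsilon.
$$
\end{thm}
\begin{proof}
Put $\gamma:=(1-\sqrt{n'/n})/2$. Choose $\eta>0$ so small that
$$
\sqrt{1-\eta}-\sqrt{(1+\eta)n'/n}-\eta\geq\gamma,\qquad 2\sqrt{1+\eta}+\eta\leq 3,
$$
and that $\|X|X|^{-1}-X'|X'|^{-1}\|<\varepsilon/2$ whenever $X$ and $X'$ are matrices over a unital C$^*$-algebra with $\gamma\leq|X|\leq 3$, $\gamma\leq|X'|\leq 3$ and $\|X-X'\|\leq 3\eta$.

Take $a$ and $g$ from Lemma \ref{lem:row}. Apply Lemma \ref{lem:gauss} to the compact set of all rows $ay$ and $(u_jav_j^*-ag_j)y$ with $y\in\U(r)$. Since $X$ is an $A$-bimodule map, we have
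$$
\gamma\leq|X(ay)|\leq 3\quad\text{and}\quad\|u_jX(ay)v_j^*-X(ag_jy)\|\leq 3\eta
$$
for any $y$ and $j$. The isometry $T(y):=X(ay)|X(ay)|^{-1}$ depends continuously on $y$, and the polar part of $u_jX(ay)v_j^*$ is $u_jT(y)v_j^*$. Therefore
$$
\|u_jT(y)v_j^*-T(g_jy)\|<\varepsilon/2.
$$
By uniform continuity, Lemma \ref{lem:perm} with a small $\delta$ gives $y_t$ and $\pi_j$ such that
$$
\|u_jT(y_t)v_j^*-T(y_{\pi_j(t)})\|<\varepsilon
$$
for any $j$ and $t$. Embed $M_\nu(\mathbb{C})\otimes M_s(\mathbb{C})$ unitally in $D$. Then
$$
T:=\sum_{t=1}^sT(y_t)\otimes e_{tt}\quad\text{and}\quad\sigma_j:=1_\nu\otimes\sum_{t=1}^se_{\pi_j(t),t}
$$
are as required.
\end{proof}

\begin{rem}\label{rem:common}
(1) If $\sigma$ and $T$ satisfy the conclusion, then so do $\sigma\otimes\sigma'$ and $T\otimes 1$ for any tuple $\sigma'$ in $\U(D)$. Since $D\otimes D\cong D$, finitely many instances of the theorem can be realized with the same $\sigma$. \\
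(2) Letting $\varepsilon\to 0$ and $n\to\infty$, we obtain a tuple $\sigma$ in the norm ultrapower $D^\omega$. Consider the subalgebra of $M_2((A\otimes D)^\omega)$ fixed by all $\Ad(u_j\sigma_j\oplus v_j\sigma_j)$. The theorem says that its projections $P=1\oplus 0$ and $Q=0\oplus 1$ satisfy $(n-1)[Q]\leq n[P]$ for any $n$. This corresponds to the first step of the proof of \cite[Lemma 6.2]{Na}.
\end{rem}

\section{Lengths of homotopies}\label{sec:length}

We now show that a unitary of small determinant can be joined to $1$ by a short chain in matrices of a universal size.

Throughout this section, $B$ is a unital nuclear $\Z$-stable C$^*$-algebra with the QTS property and $z\in\U(B)$. We assume that for some $s$ there is a piecewise smooth path $\gamma$ in $\U(M_s(B))$ from $1_s$ to $z\oplus 1_{s-1}$ with
\begin{equation}\label{eq:det}
|\Delta_\tau(\gamma)|\leq 1\qquad(\tau\in T(B)).
\end{equation}
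Nothing is assumed about $s$ or about the length of $\gamma$.

Let $\mathcal{E}$ be the Hilbert $B$-module $\overline{(1-z)B}$. The functional calculus of $z$ is a non-degenerate representation of $C_0(\mathbb{T}\setminus\{1\})$ by compact operators on $\mathcal{E}$, so it extends to bounded continuous functions. Let $h$ be the adjointable operator given by the function $e^{2\pi\ii t}\mapsto t$ $(0<t<1)$. Then $0\leq h\leq 1$, the operator $h-h^2$ is compact, and $e^{2\pi\ii h}-1=z-1$.

For $M\in\mathbb{N}$, identify the compact operators on $\mathcal{E}\oplus B^M$ with
$$
I_M:=\her(|1-z|\oplus 1_M)\subset M_{M+1}(B).
$$
We regard multipliers of $I_M$ as elements of $I_M^{**}\subset M_{M+1}(B^{**})$, and write $h$ also for $h\oplus 0_M$. A \textit{section} is a projection $P$ in the multiplier algebra of some $I_M$ such that $P-h\in I_M$. This notion is modeled on the spectral sections of Melrose and Piazza \cite{MP}. For a section $P$, put
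$$
w^P_t:=\exp\big(2\pi\ii((1-t)h+tP)\big)\qquad(0\leq t\leq 1).
$$
Since $(1-t)h+tP$ is a projection modulo $I_M$, we have $w_t^P\in 1+I_M$. Thus $w^P$ is a smooth $2\pi$-Lipschitz path in $\U(M_{M+1}(B))$ from $z\oplus 1_M$ to $1$. Duhamel's formula gives
\begin{equation}\label{eq:section}
\Delta_\tau(w^P)=\Tr_\tau(P-h).
\end{equation}

\begin{lem}\label{lem:section}
There is a section $P$ such that $\Tr_\tau(P)\leq 4$ for any $\tau\in T(B)$.
\end{lem}
\begin{proof}
We first find some section. By Kasparov's stabilization theorem, $\mathcal{H}:=\mathcal{E}\oplus\ell^2(B)$ is isomorphic to $\ell^2(B)$. Hence the exponential map from $K_0$ of the corona algebra of $\K(\mathcal{H})$ to $K_1(\K(\mathcal{H}))\cong K_1(B)$ is an isomorphism. It sends the class of $h\oplus 0$ to $\pm[z]=0$. Therefore, after adding copies of $1_{\mathcal{H}}$ and $0_{\mathcal{H}}$, the image of $h\oplus 0$ in the corona algebra is homotopic to a liftable projection, and so it is liftable.

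Using the stabilization theorem again, we get a projection on $\mathcal{E}\oplus\ell^2(B)\oplus\ell^2(B)$ which differs from $h\oplus 1\oplus 0$ by a compact operator. For large $M'$, its compression to $\mathcal{E}\oplus B^{M'}\oplus B^{M'}$ has spectrum close to $\{0,1\}$. Since $B$ is unital, this compression is equal to $h$ modulo compact operators. Functional calculus now yields a section $P$.

The concatenation of $\gamma$ and $w^P$, in a common matrix algebra, is a loop. By \eqref{eq:section}, there is $x\in K_0(B)$ such that
$$
\Delta_\tau(\gamma)+\Tr_\tau(P-h)=\tau_*(x)\qquad(\tau\in T(B)).
$$
Write $x=L[1]-[e]$, where $L\geq 3$ and $e$ is a projection in a matrix algebra over $B$. Replace $P$ by $P\oplus e$, which is a section for a larger $M$. By \eqref{eq:det} and $0\leq\Tr_\tau(h)\leq 1$, we then have
$$
L-1\leq\Tr_\tau(P)\leq L+2\qquad(\tau\in T(B)).
$$
Let $b$ be a strictly positive element of $PI_MP$. Its support projection is $P$, so $d_\tau(b)\geq L-1$ for any $\tau$. In particular $b$ is full, because every non-zero quotient of $B$ has a tracial state. By Proposition \ref{pro:strict}, $1_{L-2}$ is Cuntz subequivalent to $b$. Hence $PI_MP$ contains a projection $f$ which is equivalent to $1_{L-2}$. The section $P-f$ has trace at most $4$.
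\end{proof}

\begin{pro}\label{pro:length}
For any $N\in\mathbb{N}$, there exist unitaries $w^{(0)},\dots,w^{(N)}$ in $M_6(B)$ such that
$$
w^{(0)}=z\oplus 1_5,\quad w^{(N)}=1_6\quad\text{and}\quad\|w^{(l)}-w^{(l-1)}\|<7/N\quad(1\leq l\leq N).
$$
\end{pro}
\begin{proof}
Let $P$ be the section of Lemma \ref{lem:section}, and let $b$ be a strictly positive element of $PI_MP$. Let $b'\in M_M(B)$ be the lower right corner of $b$, and put $C:=\her(1\oplus b')$. A vector annihilated by $1\oplus b'$ is annihilated by $1\oplus 0_M$ and by $b$. Hence the support projection of $1\oplus b'$ dominates $h$ and $P$, and $w^P$ is a path in $1+C$.

The subalgebras $C_\eta:=\her(1\oplus(b'-\eta)_+)$ increase as $\eta$ decreases to $0$. Their union is dense in $C$, and each contains $B\oplus 0_M$. Approximating $w^P_{l/N}$ for $0<l<N$, we find $\eta>0$ and a chain of $N+1$ unitaries in $1+C_\eta$ from $z\oplus 1_M$ to $1$ with steps less than $7/N$.

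We have $d_\tau(b')\leq d_\tau(b)\leq 4$ for any $\tau$, so $b'$ is Cuntz subequivalent to $1_5$ by Proposition \ref{pro:strict}. Thus $(b'-\eta)_+=y^*y$ for some $y\in M_{5,M}(B)$. The polar decomposition of $1\oplus y$ gives a homomorphism from $C_\eta$ to $M_6(B)$ which is the identity on the upper left corner $B$. The image of the chain is as required.
\end{proof}

\section{Absorption theorem}\label{sec:absorption}

This section removes the remainder left by Theorem \ref{thm:comparison}. We start with a perturbation lemma.

\begin{lem}\label{lem:perturb}
Let $B$ be a unital C$^*$-algebra, and let $m$ and $v$ be tuples in $\U(M_n(B))$ and $\U(M_{n'}(B))$, respectively. Let $T\in M_{n,n'}(B)$ be an isometry with $\|mT-Tv\|<\eta\leq 1/4$. Then there is a tuple $\kappa$ of unitaries in the corner of $1-TT^*$ such that $\|m-(TvT^*+\kappa)\|<4\eta$.
\end{lem}
\begin{proof}
Put $P:=TT^*$ and $v':=TvT^*$. Then $\|Pm-v'\|=\|mP-v'\|<\eta$. Hence $v'+(1-P)m(1-P)$ has distance less than $2\eta$ from $m$. Its components are invertible, and their polar parts form a tuple $v'+\kappa$ at distance less than $4\eta$ from $m$.
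\end{proof}

The next lemma is the familiar device which derives stable uniqueness from a homotopy; see, for example, \cite{Da}.

\begin{lem}\label{lem:stable}
Let $B$ be a unital C$^*$-algebra, $0<\varepsilon\leq 1$, and let $v^{(0)},\dots,v^{(N)}$ be tuples in $\U(B)$ with $\|v^{(l)}-v^{(l-1)}\|<\varepsilon$. Suppose that for $1\leq l\leq N$ there are a tuple $m^{(l)}$ in $\U(M_{n_l}(B))$ and an isometry $T_l\in M_{n_l,1}(B)$ with $\|m^{(l)}T_l-T_lv^{(l)}\|<\varepsilon/4$. Then
$$
v^{(0)}\oplus\bigoplus_{l=1}^Nm^{(l)}\sim_{3\varepsilon}v^{(N)}\oplus\bigoplus_{l=1}^Nm^{(l)}.
$$
\end{lem}
\begin{proof}
Take $\kappa^{(l)}$ from Lemma \ref{lem:perturb}, and put
$$
y:=v^{(0)}\oplus\bigoplus_{l=1}^N(T_lv^{(l)}T_l^*+\kappa^{(l)}),\qquad
y':=v^{(N)}\oplus\bigoplus_{l=1}^N(T_lv^{(l-1)}T_l^*+\kappa^{(l)}).
$$
The first summand and the ranges of $T_1,\dots,T_N$ are $N+1$ orthogonal copies of the module $B$. The unitary which permutes them cyclically and fixes their complement conjugates $y$ to $y'$. The left-hand side of the assertion has distance less than $\varepsilon$ from $y$, and the right-hand side has distance less than $2\varepsilon$ from $y'$.
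\end{proof}

\begin{thm}\label{thm:absorption}
Let $A$ be a unital nuclear C$^*$-algebra with the QTS property, and let $u$ be a tuple in $\SU(A)$. For any $\varepsilon>0$, there is a tuple $m$ in $\U(D)$ such that $u\otimes m\sim_\varepsilon 1\otimes m$ in $A\otimes D$.
\end{thm}
\begin{proof}
It suffices to obtain the error $4\varepsilon$ for $\varepsilon\leq 1$. Choose $N$ with $7/N<\varepsilon$ and a power $n$ of $\ell$ with $n\geq 12+24N$. Put $\eta:=\min\{\varepsilon,1/n\}/4$ and $B:=A\otimes D$. We write $\sigma$ for $1\otimes\sigma$.

\textit{Step 1: splitting off a remainder.} By Theorem \ref{thm:comparison}, there are a tuple $\sigma$ in $\U(D)$ and an isometry $T\in M_{n,n-1}(B)$ with
$$
\|(u\otimes\sigma)^{\oplus n}T-T\sigma^{\oplus(n-1)}\|<\eta.
$$
Let $T'$ consist of the first $n-2$ columns of $T$, and put $Q:=1-TT^*$ and $Q':=1-T'(T')^*$. In the Murray-von Neumann semigroup we have $[Q]+(n-1)[1]=[1]+(n-1)[1]$. Using this relation $n$ times, we get
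$$
n[Q']=n[Q]+n[1]=2n[1].
$$
Replace $D$ by $D\otimes M_n(\mathbb{C})\cong D$, and $\sigma,T$ by $\sigma\otimes 1,T\otimes 1$. Then $Q'$ is equivalent to $1_2$, so $T'$ can be completed to a unitary $W\in M_n(B)$ by placing two columns in front of it. By Lemma \ref{lem:perturb}, there is a tuple $\rho$ in $\U(M_2(B))$ such that
\begin{equation}\label{eq:remainder}
\|W^*(u\otimes\sigma)^{\oplus n}W-\rho\oplus\sigma^{\oplus(n-2)}\|<4\eta.
\end{equation}

\textit{Step 2: a short homotopy of the remainder.} Put $z_j:=\rho_j(\sigma_j^{\oplus 2})^*$. By \eqref{eq:remainder}, $z_j\oplus 1_{n-2}$ has distance less than $1/n$ from
$$
\big(W^*(u_j\otimes 1)^{\oplus n}W\big)\big(W^*\sigma_j^{\oplus n}W(\sigma_j^{\oplus n})^*\big).
$$
The first factor belongs to $\SU(M_n(B))$ by normality. So does the second by Lemma \ref{lem:su}(ii), since $\U(D)$ is connected. Hence Lemma \ref{lem:su}(iii) shows that $z_j$ satisfies \eqref{eq:det} as a unitary of $M_2(B)$. (If $n$ is odd, add a summand $1$ to the path.)

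The algebra $M_2(B)$ is nuclear and $\Z$-stable and has the QTS property. Apply Proposition \ref{pro:length} to each $z_j$, and multiply the resulting chain on the right by $\sigma_j^{\oplus 12}$. We obtain tuples $\rho^{(0)},\dots,\rho^{(N)}$ in $\U(M_{12}(B))$ with
$$
\rho^{(0)}=\rho\oplus\sigma^{\oplus 10},\qquad\rho^{(N)}=\sigma^{\oplus 12},\qquad\|\rho^{(l)}-\rho^{(l-1)}\|<\varepsilon.
$$

\textit{Step 3: absorbing the remainder.} Apply Theorem \ref{thm:comparison} to the algebra $M_{12}(B)$, the tuples $\sigma^{\oplus 12}$ and $\rho^{(l)}$, and the integers $1<2$. By Remark \ref{rem:common}(1), there are a single tuple $\sigma'$ in $\U(D)$ and isometries $T_l\in M_{2,1}(M_{12}(B)\otimes D)$ such that, with $m_0:=\sigma\otimes\sigma'$,
$$
\|m_0^{\oplus 24}\,T_l-T_l(\rho^{(l)}\otimes\sigma')\|<\varepsilon/4\qquad(1\leq l\leq N).
$$
Lemma \ref{lem:stable} gives
$$
(\rho^{(0)}\otimes\sigma')\oplus m_0^{\oplus 24N}\sim_{3\varepsilon}m_0^{\oplus(12+24N)}.
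$$
Since $n-12\geq 24N$, this and \eqref{eq:remainder} imply
$$
(u\otimes m_0)^{\oplus n}\sim_\varepsilon(\rho^{(0)}\otimes\sigma')\oplus m_0^{\oplus(n-12)}\sim_{3\varepsilon}(1\otimes m_0)^{\oplus n}.
$$
Thus the tuple $m:=m_0^{\oplus n}$ in $M_n(D\otimes D)\cong D$ is as required.
\end{proof}

\section{Existence of almost equivariant maps}\label{sec:exist}

Our next task is to verify the assumption of Proposition \ref{pro:criterion}. In the following proposition, $\SU(n)$ acts on $I\otimes M_n(\mathbb{C})$ through multipliers, so $I$ need not contain any projections.

\begin{pro}\label{pro:map}
Let $I$ be a non-unital nuclear C$^*$-algebra with the QTS property, and let $u$ be a tuple in $\SU(I)$. For any $\varepsilon>0$ and $n_0\in\mathbb{N}$, there exist a power $n\geq n_0$ of $\ell$, a tuple $m$ in $\SU(n)$ and a $2$-Lipschitz map $V:\SU(n)\to\SU(I\otimes M_n(\mathbb{C}))$ such that
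$$
\|(u_j\otimes 1)V(x)-V(m_jx)\|<\varepsilon
$$
for any $j$ and $x\in\SU(n)$.
\end{pro}
\begin{proof}
We identify $M_n(\mathbb{C})$ with $1\otimes M_n(\mathbb{C})$. Apply Theorem \ref{thm:absorption} to $I^\sim$ and approximate. This gives a power $n\geq n_0$ of $\ell$, a tuple $m$ in $\U(n)$ and a unitary $W\in I^\sim\otimes M_n(\mathbb{C})$ with $\|WmW^*-u\otimes m\|<\varepsilon/2$. Multiplying $m_j$ by a scalar, we may assume that $m_j\in\SU(n)$.

The scalar part $W_0\in\U(n)$ of $W$ satisfies $\|W_0mW_0^*-m\|<\varepsilon/2$. Replacing $W$ by $WW_0^*$, we have
$$
W\in\U(I\otimes M_n(\mathbb{C}))\quad\text{and}\quad\|m_j^*Wm_j-(u_j\otimes 1)W\|<\varepsilon.
$$
Define
$$
V(x):=x^*WxW^*.
$$
This map is $2$-Lipschitz. If $x_t$ is a smooth path in $\SU(n)$ starting at $1$, then $V(x_t)$ satisfies the assumption of Lemma \ref{lem:su}(i), because tracial states extend to multipliers. Hence $V$ takes values in $\SU(I\otimes M_n(\mathbb{C}))$. Since $x$ commutes with $u_j\otimes 1$, we have
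$$
V(m_jx)-(u_j\otimes 1)V(x)=x^*\big(m_j^*Wm_j-(u_j\otimes 1)W\big)xW^*,
$$
and the estimate follows.
\end{proof}

\begin{thm}\label{thm:z}
If $A$ is a nuclear $\Z$-stable C$^*$-algebra with the QTS property, then $A$ satisfies the assumption of Proposition \ref{pro:criterion}.
\end{thm}
\begin{proof}
Let $u_j=e^{\ii h_j}$ with $h_1,\dots,h_k\in A_0$, and let $\varepsilon>0$ and $n_0\in\mathbb{N}$. Since $\Z$ is strongly self-absorbing, there are isomorphisms $A\otimes\Z\to A$ which send each $h_j\otimes 1$ arbitrarily close to $h_j$. For coprime $p$ and $q$, the dimension drop algebra
$$
Z_{p,q}:=\{f\in C([0,1],M_p(\mathbb{C})\otimes M_q(\mathbb{C}))\;|\;f(0)\in 1\otimes M_q(\mathbb{C}),\ f(1)\in M_p(\mathbb{C})\otimes 1\}
$$
embeds unitally in $\Z$ (see \cite{JS} and \cite[Section 2]{Ror}). Hence it suffices to construct $V$ with values in $\SU(A\otimes Z_{p,q})$, for the unitaries $u_j\otimes 1$ and with error $3\varepsilon$.

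Write $u_j=a_j(t)b_j(t)$, where $a_j(t):=e^{\ii th_j}$ and $b_j(t):=e^{\ii(1-t)h_j}$. Put $I:=C_0((0,1],A)$. For $\tau\in T(I)$, the map $a\mapsto\tau(t\otimes a)$ is a bounded positive trace on $A$, so $a_j\in\SU(I)$. In the same way, $b_j\in\SU(C_0([0,1),A))$.

The algebra $I$ is nuclear. It has the QTS property because each simple unital quotient of $I$ factors through a point evaluation. Proposition \ref{pro:map} with $\ell=2$ gives a power $p\geq n_0$ of $2$, a tuple $m$ in $\SU(p)$ and a $2$-Lipschitz map $V_1:\SU(p)\to\SU(I\otimes M_p(\mathbb{C}))$ such that
\begin{equation}\label{eq:first}
\|a_jV_1(x)-V_1(m_jx)\|<\varepsilon.
\end{equation}
Here and below, tensor factors $1$ are omitted. Next, put
$$
J:=\{f\in C([0,1],A\otimes M_p(\mathbb{C}))\;|\;f(0)\in A\otimes 1,\ f(1)=0\}.
$$
Like $I$, this algebra is nuclear and has the QTS property, and $b_j\in\SU(J)$. Since $V_1(x)$ takes the value $1$ at $t=0$, conjugation by $V_1(x)$ is an automorphism of $J$. Therefore
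$$
c_j(x):=V_1(x)^*b_jV_1(x)\in\SU(J).
$$
The elements $c_j(x)$ form a compact set. Choose a finite subset $F'\subset\SU(J)$ and Borel maps $w_j:\SU(p)\to F'$ with $\|c_j(x)-w_j(x)\|<\varepsilon$. Proposition \ref{pro:map} with $\ell=3$ gives a power $q\geq n_0$ of $3$, elements $m'_w\in\SU(q)$ for $w\in F'$ and a $2$-Lipschitz map $V_2:\SU(q)\to\SU(J\otimes M_q(\mathbb{C}))$ such that
\begin{equation}\label{eq:second}
\|wV_2(y)-V_2(m'_wy)\|<\varepsilon\qquad(w\in F').
\end{equation}
Both $I\otimes M_p(\mathbb{C})\otimes 1$ and $J\otimes M_q(\mathbb{C})$ are subalgebras of $A\otimes Z_{p,q}$. Define
$$
V(x,y):=V_1(x)V_2(y)\in\SU(A\otimes Z_{p,q}),\qquad R_j(x,y):=(m_jx,\,m'_{w_j(x)}y).
$$
Then $V$ is $2$-Lipschitz in each variable, and $R_j$ preserves the measure by Fubini's theorem. Since
$$
u_jV(x,y)=a_jV_1(x)\,c_j(x)\,V_2(y),
$$
the inequalities \eqref{eq:first} and \eqref{eq:second} give $\|u_jV(x,y)-V(R_j(x,y))\|<3\varepsilon$.
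\end{proof}

In a stable algebra there is no restriction on the number of summands, and Section \ref{sec:length} is not needed.

\begin{thm}\label{thm:k}
If $A$ is a stable nuclear C$^*$-algebra, then $A$ satisfies the assumption of Proposition \ref{pro:criterion}.
\end{thm}
\begin{proof}
Since $T(A)=\emptyset$, we have $\SU(A)=\U_0(A)$. Let $u_j=e^{\ii h_j}$, $0<\varepsilon\leq 1$ and $n_0\in\mathbb{N}$. Choose $N$ such that the tuples $v^{(l)}_j:=e^{\ii(1-l/N)h_j}$ satisfy $\|v^{(l)}-v^{(l-1)}\|<\varepsilon$.

Apply Lemma \ref{lem:row} to $A^\sim$, the tuple $v^{(l)}$ and the trivial tuple. If $\eta$ is small, then $T_l:=a^*(aa^*)^{-1/2}$ is an isometry with $\|gT_l-T_lv^{(l)}\|<\varepsilon/4$. Hence Lemma \ref{lem:stable} gives a tuple $m$ of scalar unitary matrices such that $u\oplus m\sim_{3\varepsilon}1\oplus m$ over $A^\sim$. Adding a scalar diagonal block to $m$, we may assume that $m$ is a tuple in $\SU(n)$ with $n\geq n_0$.

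Removing the scalar part of the implementing unitary as in Proposition \ref{pro:map}, we get $W\in\U(M_{n+1}(A))$ with $\|W(1\oplus m)W^*-u\oplus m\|<6\varepsilon$. The map
$$
V_1(x):=(1\oplus x)^*W(1\oplus x)W^*
$$
from $\SU(n)$ to $\U_0(M_{n+1}(A))$ is $2$-Lipschitz. Since $1\oplus x$ commutes with $u_j\oplus 1_n$, it satisfies $\|(u_j\oplus 1_n)V_1(x)-V_1(m_jx)\|<6\varepsilon$.

By stability, there are isomorphisms $M_{n+1}(A)\to A$ which send each $h_j\oplus 0_n$ arbitrarily close to $h_j$. Let $V(x,y)$ be the image of $V_1(x)$ under one of them, and take $p=q=n$ and $R_j(x,y):=(m_jx,y)$. The error can be made less than $7\varepsilon$, which suffices.
\end{proof}

\section{Characterization and extreme amenability}\label{sec:main}

We can now prove Theorems A and B. The implications (i)$\Rightarrow$(iii)$\Rightarrow$(iv) below are known for all C$^*$-algebras (see \cite{AST}), and we include their short proofs.

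\begin{thm}\label{thm:main}
Let $A$ be a C$^*$-algebra which is $\Z$-stable or stable. The following are equivalent: \\
(i) $\U(A)$ is amenable, \\
(ii) $\SU(A)$ is extremely amenable, \\
(iii) $A^{\sim}$ is strongly amenable, \\
(iv) $A$ is nuclear and has the QTS property.
\end{thm}
\begin{proof}
(iv)$\Rightarrow$(ii). Combine Theorem \ref{thm:z} or Theorem \ref{thm:k} with Proposition \ref{pro:criterion}.

(ii)$\Rightarrow$(i). The group $\U_0(A)/\SU(A)$ is abelian by Lemma \ref{lem:su}(ii). The natural map $\U(A)/\U_0(A)\to K_1(A)$ is injective. This is standard for stable algebras, and it is Jiang's theorem \cite{Ji} for $\Z$-stable ones (see also \cite{Hua}). Hence $\U(A)/\SU(A)$ is solvable. Since amenability of topological groups is preserved by extensions, $\U(A)$ is amenable.

(i)$\Rightarrow$(iii). The map $u\mapsto u\otimes u^*$ is bounded and Lipschitz for $\|\cdot\|_\wedge$. Average it with a left invariant mean on the bounded uniformly continuous functions on $\U(A)$. We obtain an element $\Theta$ of the weak$^*$ closed convex hull of its range in the second dual of the projective tensor product, with $v\Theta v^*=\Theta$ for any $v\in\U(A)$. Since $\U(A)$ spans $A^\sim$, the Hahn-Banach theorem yields an approximate diagonal in the convex hull.

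(iii)$\Rightarrow$(iv). Amenable C$^*$-algebras are nuclear \cite{Co}. Let $\sum_i\lambda_iu_i\otimes u_i^*$ be an approximate diagonal consisting of convex combinations, and let $\varphi$ be a state on $A^\sim$ which vanishes on a given proper closed ideal. Every cluster point of the states $\sum_i\lambda_i\varphi(u_i^*\,\cdot\,u_i)$ is tracial and vanishes on that ideal.
\end{proof}

Let $\overline{\mathrm{Inn}}_0(A)$ be the closure of $\{\Ad(u)\;|\;u\in\U_0(A)\}$ in $\Aut(A)$.

\begin{cor}\label{cor:aut}
Let $A$ be a nuclear C$^*$-algebra with the QTS property which is $\Z$-stable or stable. Then $\overline{\mathrm{Inn}}_0(A)$ is extremely amenable. In particular, $\Aut(\Z)$ and $\Aut(\W)$ are extremely amenable, and so is $\Aut(\mathcal{D})$ for every finite strongly self-absorbing C$^*$-algebra $\mathcal{D}$.
\end{cor}
\begin{proof}
Extreme amenability passes along continuous homomorphisms with dense range. So it is enough to approximate $\Ad(e^{\ii h})$, for self-adjoint $h\in A$, by elements of $\Ad(\SU(A))$. Take the net of Theorem \ref{thm:ozawa} for $A^\sim$, and put
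$$
s:=\sum_ia_i^*a_i,\qquad h':=\sum_ia_iha_i^*,\qquad h'':=h-s^{1/2}hs^{1/2}.
$$
Then $h-h'-h''\in A_0$, so $v:=e^{\ii h}e^{-\ii h'}e^{-\ii h''}$ belongs to $\SU(A)$ by Lemma \ref{lem:su}(i). Along the net, $h''$ tends to $0$, while $h'$ is bounded and asymptotically central. Hence $\Ad(v)$ converges to $\Ad(e^{\ii h})$.

A finite strongly self-absorbing C$^*$-algebra $\mathcal{D}$, such as $\Z$, is simple, nuclear, monotracial and $\Z$-stable \cite{TW}, \cite{Wi}. We have $\Aut(\mathcal{D})=\overline{\mathrm{Inn}}_0(\mathcal{D})$ by \cite[Theorem 2.2]{DW} and \cite{Wi}. The algebra $\W$ is simple, non-unital, nuclear and $\Z$-stable. Each of its automorphisms preserves the unique tracial state, and hence is approximately inner by unitaries in $\W^\sim$ \cite{J}, \cite{Raz}. Finally, $\U(\W)$ is connected since $K_1(\W)=0$. Thus $\Aut(\W)=\overline{\mathrm{Inn}}_0(\W)$.
\end{proof}

\begin{rem}
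(1) Under the equivalent conditions of Theorem \ref{thm:main}, the normal subgroup $\SU(A)$ acts trivially on every minimal compact $\U(A)$-space. For example, the determinant identifies $\U(\Z)/\SU(\Z)$ with $\mathbb{R}/\mathbb{Z}$, so the universal minimal flow of $\U(\Z)$ is the circle. \\
(2) Finiteness of $\mathcal{D}$ is necessary in Corollary \ref{cor:aut}. If $\Aut(\mathcal{D})$ is amenable, then it fixes a state, and this state is tracial. \\
(3) Theorem \ref{thm:absorption} holds for every unital nuclear C$^*$-algebra $A$ with the QTS property. We used $\Z$-stability of $A$ to bring the maps $V$ back into $\U(A)$ and to control $\U(A)/\U_0(A)$. Our arguments do not decide the conjecture of \cite{AST} for algebras such as $C(X,M_2(\mathbb{C}))$, where it contains the problem of Carey and Grundling \cite{CG} on the amenability of gauge groups.
\end{rem}

\end{document}
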